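# Multiple correlation sequences along polynomials, and jointly intersective recurrence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_1,\dots,T_k$ be commuting invertible measure preserving transformations of a probability space, and let $p_1,\dots,p_k$ be polynomials $\mathbb Z^d\to\mathbb Z$. We show that $\int f_0\cdot T_1^{p_1(n)}f_1\cdots T_k^{p_k(n)}f_k\,d\mu$ is the sum of a nilsequence and a sequence that tends to zero in uniform density along every polynomial mapping with Zariski dense image. From the structure theorem behind this decomposition we also deduce the joint intersectivity conjecture of Bergelson, Leibman and Lesigne for the iterates $T_i^{p_i(n)}$.

## 0. Introduction

A *sequence* is a bounded function on some $\mathbb Z^d$, and all polynomials are integer valued. A *basic nilsequence* has the form $f(\eta(n)x)$, where $x$ is a point of a compact nilmanifold, $\eta$ is an action of $\mathbb Z^d$ on it by translations, and $f$ is continuous. *Nilsequences* are the uniform limits of basic ones. A sequence $\lambda$ is *null* if the averages of $|\lambda|$ tend to zero along every Følner sequence.

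Call a polynomial mapping $P\colon\mathbb Z^e\to\mathbb Z^d$ *dominant* if no nonzero polynomial vanishes on its image. (For $d=1$ this means that $P$ is nonconstant.) Call $\lambda$ *strongly null* if $\lambda\circ P$ is null for every dominant $P$, the identity included.

Bergelson, Host and Kra [BHK] split the linear multiple correlation sequences of an ergodic transformation into a nilsequence and a null-sequence. Leibman [L2, Theorem 0.1] did so for polynomial iterates, in several variables, of an arbitrary single transformation. For commuting transformations, an approximate decomposition was found by Frantzikinakis [Fr]. After the work of Frantzikinakis and Kuca [FK1] and of Leng [Lg], Andreevski and Hernández [AH] obtained the exact decomposition for one-variable polynomial iterates in any nilpotent group.

These theorems say nothing about the null component on a sparse set such as the squares. For one transformation, Le [Le] proved that it remains null along polynomials. For two commuting transformations, the averages along $p(n)$ were compared with those along $n$ in [FK2]. We treat any number of commuting transformations.

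**Theorem 0.1.** *Let $T_1,\dots,T_k$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$, let $p_1,\dots,p_k$ be polynomials $\mathbb Z^d\to\mathbb Z$, and let $f_0,\dots,f_k\in L^\infty(X)$. Then*
$$\varphi(n)=\int f_0\cdot T_1^{p_1(n)}f_1\cdots T_k^{p_k(n)}f_k\,d\mu$$
*is the sum of a nilsequence and a strongly null sequence.*

The class of dominant mappings cannot be enlarged. If $r\ne0$ vanishes on the image of $P$, the indicator of $\{r=0\}$ is a null correlation sequence of a Bernoulli shift, and it equals $1$ along $P$.

Write $\mathbf M$ for the limit of averages, when it exists along every Følner sequence. Theorem 0.1 and Lemma 1.2 below give, for dominant $P$, the limit formula
$$\mathbf M_n\,\varphi(P(n))=\lim_{w\to\infty}\mathbf M_{n,t}\,\varphi(P(n)+w!\,t).$$
Thus the mean of $\varphi$ along $P$ depends only on the distribution of $P$ in residue classes.

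Polynomials are *jointly intersective* if they have a common root modulo every positive integer. This condition is necessary for multiple recurrence. Bergelson, Leibman and Lesigne [BLL] proved it sufficient for one transformation, and conjectured the same for commuting ones. The conjecture was proved for $k=2$ in [FK2], and for pairwise independent polynomials by Frantzikinakis and Sclosa [FS], who record it as open for three equal polynomials. We prove the conjecture as stated in [FS], and in any number of variables.

**Theorem 0.2.** *Let $T_i$, $p_i$ be as above, with $p_1,\dots,p_k$ jointly intersective. If $\mu(A)>0$, then*
$$\mathbf M_n\,\mu\bigl(A\cap T_1^{-p_1(n)}A\cap\dots\cap T_k^{-p_k(n)}A\bigr)>0.$$

By the correspondence principle, given $v_1,\dots,v_k\in\mathbb Z^\ell$, every subset of $\mathbb Z^\ell$ of positive upper Banach density then contains $x,x+p_1(n)v_1,\dots,x+p_k(n)v_k$ with $n\neq0$.

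Both theorems come from Theorem 4.2. It says that, on an extension, $\prod_jf_j(T_j^tx)$ is close, uniformly in $t$, to a nilsequence depending on $x$ plus a term that is negligible after any polynomial substitution for $t$. We remove the functions one at a time. This creates nilsequence weights attached to the points $T_j^tx$. The induction closes because it can be arranged that only one point other than $x$ ever carries a weight.

Several techniques are borrowed. We use PET induction [B] combined with concatenation [TZ] as in [DFKS], Host's extensions [H], and relative concatenation [DKKST]. The Cauchy–Schwarz steps in Proposition 3.2 and Theorem 4.2 are versions of the degree lowering of Peluse and Prendiville [PP] and the seminorm smoothing of [FK1]. Section 5 follows the strategy of [FS] and the removal argument of Tao [T] and Austin [A]. We do not treat iterates such as $T^{p(n)}S^{q(n)}$, or nilpotent groups, and we do not track the step of the nilsequences.

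## 1. Nilsequences and box factors

Nilsequences form a closed shift-invariant $*$-algebra and have means. They are stable under polynomial substitutions and under interlacing along the cosets of a sublattice. If $\psi$ is a nilsequence and $\lambda$ is null, then $\|\psi\|_\infty\le\|\psi+\lambda\|_\infty$. See [L2, §2].

The orbit closure, under shifts, of a countable tuple of nilsequences will be called a *hull*. A hull is minimal, distal and uniquely ergodic, and its points are tuples of nilsequences. Distal extensions of minimal systems have relatively invariant measures [Gl]. So, for a factor map of hulls, the invariant measure has a unique *continuous* disintegration. If such a map is a measure isomorphism, this disintegration is a continuous equivariant section, and the map is a homeomorphism by minimality.

An *integral of nilsequences* is $\int\omega_x(n)\,d\nu(x)$, where $\nu$ is finite and $(\omega_x)$ is a bounded measurable family of nilsequences.

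**Theorem 1.1** ([L2, Theorem 0.5]). *An integral of nilsequences is the sum of a nilsequence and a null-sequence.*

The next lemma is a several-variable form of an observation in [Le].

**Lemma 1.2.** *If $a$ is an integral of nilsequences and $P$ is dominant, then $\mathbf M(a\circ P)=\lim_w\mathbf M_{n,t}\,a(P(n)+w!\,t)$. If $a$ is null, it is strongly null.*

**Proof.** By dominated convergence and approximation, we may take $a(n)=f(\eta(n)x)$, with the orbit of $x$ dense. For large $w$, the group $\eta(w!\mathbb Z^d)$ acts minimally on each connected component. On each coset of a suitable sublattice, $P$ is a constant plus $w!P'$ with $P'$ dominant. So we must show that $\eta(w!P'(n))y$ is well distributed in the component of $y$.

By [L1] it suffices to check this on the maximal factor-torus. There, a nontrivial character evaluated at $\eta(w!t)y$ is $e^{2\pi i\theta(t)}$, where $\theta\in\mathbb R[t]$ has an irrational nonconstant coefficient. So does $\theta\circ P'$, because substitution of $P'$ is injective on $\mathbb Q[t]/\mathbb Q$. Weyl's theorem gives the first assertion. Apply it to $|a|^2$ to get the second. ∎

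A *$\Gamma$-system* is a standard probability space with a measure preserving action of a finitely generated free abelian group $\Gamma$. (Standard spaces suffice for Theorems 0.1 and 0.2.) We allow an *extension* of $X$ to be a $\Gamma\oplus\mathbb Z^r$-system, with $\mathbb Z^r$ acting trivially on $X$. Any two extensions have a common one, their relative product.

Let $I(H)$ be the factor of $H$-invariant sets. A list $\mathcal H=(H_1,\dots,H_r)$ of subgroups defines the cubic self-joining $X^{\mathcal H}$ of $2^r$ copies of $X$. It also defines the function $f^\otimes=\bigotimes_{\epsilon\in\{0,1\}^r}C^{|\epsilon|}f$, where $C$ is conjugation, and the box seminorm $\|f\|_{\mathcal H}^{2^r}=\int f^\otimes$. There is a factor $Z(\mathcal H)$ with $\|f\|_{\mathcal H}=0$ if and only if $f\perp Z(\mathcal H)$; for one group, $Z(H)=I(H)$.

In a list, an element stands for the group it generates and $H^s$ for $s$ copies of $H$. A factor with entries $H^\infty$ is the join of the corresponding factors over all finite $s$. We use the following facts; see [H], [TZ] and [DFKS] for the first four.

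**(Z1)** The order of the list is immaterial. Lengthening the list or shrinking a group enlarges the seminorm and the factor. If $b_l$ is $H_l$-invariant and $|b_l|\le1$, then $|\int f\prod b_l|\le\|f\|_{\mathcal H}$.

**(Z2)** $\|f\|_{\mathcal H}^{2^r}$ is the mean over $h\in\prod H_l$ of $\int\prod_\epsilon C^{|\epsilon|}T^{\epsilon\cdot h}f$. If $|f|\le 1$, it equals $\int fD$ for a $Z(\mathcal H)$-measurable $D$ with $|D|\le1$. For the diagonal action on $X^{\mathcal H}$ we have $\|f^\otimes\|_{\mathcal K}=\|f\|_{\mathcal H,\mathcal K}^{2^r}$.

**(Z3)** The seminorms do not change in extensions. The projection onto $Z(\mathcal H)$ commutes with the projection onto any factor.

**(Z4)** $Z(\mathcal H)\cap Z(\mathcal K)\subseteq Z\bigl((H+K)_{H\in\mathcal H,K\in\mathcal K}\bigr)$. This is the concatenation theorem of [TZ], and by (Z3) it passes to infinite multiplicities. The factor $Z(H_1^\infty,\dots,H_r^\infty)$ depends only on the rational spans of the $H_l$.

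Call a bounded function $f$ *$H$-nil* if $h\mapsto f(T^hx)$ is a nilsequence on $H$ for almost every $x$.

**(Z5)** The $H$-nil functions form a dense subspace of $L^2(Z(H^\infty))$.

This is the structure theorem ([HK1], and [Gr] in higher rank) applied to ergodic components, as in [CFH, Proposition 3.1]. Indeed, dual functions span a dense subspace, and on almost every component they are continuous functions on an inverse limit of nilsystems.

**Lemma 1.3.** *Let $\Gamma=\Gamma_0\oplus K_1\oplus\dots\oplus K_r$. Let $\mathcal E$ be a finite, possibly empty, list of subgroups of $\Gamma_0$, and let $U\le\Gamma_0$. Every $\Gamma$-system has an extension, with the same group, in which*
$$I(U)\cap Z(\mathcal E,K_1,\dots,K_r)\subseteq\bigl(I(U)\cap Z(\mathcal E)\bigr)\vee I(U+K_1)\vee\dots\vee I(U+K_r).$$
*Here $Z(\emptyset)$ is trivial. If $R\in\Gamma_0$ and the system is generated by $R$-nil functions, so is the extension. Countably many such inclusions can be achieved at once.*

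**Proof.** Denote the right side by $J$. On $X^{(K_1,\dots,K_r)}$, let $\Gamma_0$ act diagonally and let $K_l$ act only on the coordinates with $\epsilon_l=0$. The coordinate $\epsilon=0$ is a factor map onto $X$, and each other coordinate is fixed by some $K_l$.

Let $f$ be $U$-invariant with $|f|\le1$, and put $N=2^{r+|\mathcal E|}$. By (Z2),
$$\|f\|_{\mathcal E,K_1,\dots,K_r}^{N}=\int f^\otimes D\le\|E(f|J)\|_1,$$
where $D$ is the $\mathcal E$-dual function of $f^\otimes$, which is $U$-invariant.

Iterate the construction, treating each prescribed set of data infinitely often, and take the inverse limit. There the inequality holds for all $U$-invariant $f$ with $|f|\le1$, by approximation. Hence $U$-invariant functions orthogonal to $J$ are orthogonal to $Z(\mathcal E,K_1,\dots,K_r)$, which gives the inclusion. Since $R$ acts diagonally, generation by $R$-nil functions is preserved. ∎

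Any list $\mathcal K$ can be put in the position required by the lemma. For each entry $K$, adjoin to $\Gamma$ a new, trivially acting copy $K'$, and replace $K$ by $\{k+k':k\in K\}$. We call the resulting list a *separated copy* of $\mathcal K$.

## 2. Families of nilsequences and their models

Now let $\Gamma=\mathbb Z^\ell\oplus\mathbb Z$ and $R=(0,1)$. Elements of $\mathbb Z^\ell$ are called *horizontal*, and adjoined generators are always horizontal. For a $\Gamma$-system $Y$, let $\mathcal C(Y)$ be the algebra of $R$-nil functions, and put
$$\|g\|_*=\bigl\|\sup_t|R^tg|\bigr\|_2 .$$
Conditional expectations onto factors do not increase this norm.

**Lemma 2.1.** (a) *Conditional expectations onto factors preserve $\mathcal C(Y)$.*

(b) *Let $\mathcal A\subseteq\mathcal C(Y)$ be an $R$-invariant unital $*$-algebra. Every $g\in\mathcal C(Y)$ measurable with respect to $\sigma(\mathcal A)$ is a $\|\cdot\|_*$-limit of a uniformly bounded sequence in $\mathcal A$.*

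**Proof.** (a) Almost every $R$-trajectory of the conditional expectation is an integral of nilsequences. By Theorem 1.1, it is generic for a measure supported on a hull. Almost every trajectory of a stationary process lies in the support of the measure for which it is generic. So it is a nilsequence.

(b) We may assume that $\mathcal A$ is countably generated. For almost every $y$, compare the hull of the trajectories at $y$ of the generators with the hull obtained by adding $g$. The projection between them is a measure isomorphism, hence a homeomorphism.

By the Stone–Weierstrass theorem, there are therefore $a_m\in\mathcal A$ and a countable partition of $Y$ into $R$-invariant sets $D_m\in\sigma(\mathcal A)$ such that $\sup_t|R^t(g-a_m)|<\varepsilon$ on $D_m$. It remains to approximate $1_{D_m}$. Choose $a\in\mathcal A$ close to it in $L^2$. By unique ergodicity of hulls, the ergodic averages of $a$ converge in $\|\cdot\|_*$ to $E(a|I(R))$. On invariant functions, $\|\cdot\|_*$ is the $L^2$ norm.

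To make the approximants bounded, compose them with polynomial approximations of the retraction onto a disc. ∎

In particular, martingales of a function in $\mathcal C(Y)$ along increasing factors converge in $\|\cdot\|_*$. Also, if $\mathcal C(Y)$ generates $Y$, then every factor of $Y$ is generated by $R$-nil functions.

Let $X$ be a $\mathbb Z^\ell$-system, and let $\Gamma$ act on $X\times\mathbb Z$ by $(v,m)(x,t)=(T^vx,t+m)$. A *family on $X$* is a bounded measurable function $G(x,t)$. We put
$$\|G\|_\circ=\sup_t\|G(\cdot,t)\|_2 .$$
A *nilfamily* is an $R$-nil family. A *polynomial family* is an element of the algebra generated by the functions $F(T^{\mathbf p(t)}x,t)$, with $F$ a nilfamily and $\mathbf p\colon\mathbb Z\to\mathbb Z^\ell$ a polynomial.

Given countably many families, consider the law, on $X\times\{t\}$, of the array of all their $\Gamma$-translates. The weak mean of these laws over $t$, if it exists, defines a $\Gamma$-system, their *model*. We write $\tilde G$ for the coordinate function corresponding to $G$. A nilfamily $F$ has a model, by unique ergodicity of hulls, and $\tilde F$ is $R$-nil. We say that a nilfamily $F$ *realizes* $g\in\mathcal C(Y)$ if the translates of $g$ and those of $\tilde F$ have the same joint law.

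Passing to the model appears to lose all information about individual values of $t$. For nilfamilies it does not.

**Lemma 2.2.** *Let $F$ on $X$ realize $g_0\in\mathcal C(Y)$. Let $Y'$ be an extension of $Y$, and let $\mathcal A\subseteq\mathcal C(Y')$ be a countably generated invariant $*$-algebra containing $g_0$. Then there are an extension $X'$ of $X$ and an equivariant $*$-homomorphism $g\mapsto\hat g$ from $\mathcal A$ to nilfamilies on $X'$ such that $\hat g_0=F$, each $\hat g$ realizes $g$, and $\|\hat g\|_\circ\le\|g\|_*$. If $g$ is $H$-nil and $R\in H$, then $\hat g$ is $H$-nil.*

**Proof.** Replace $Y'$ by the compact space of arrays of translates of the generators. Let $\int m\,d\kappa(m)$ be the $R$-ergodic decomposition of its measure. Almost every $m$ is the invariant measure of a hull $K_m$. Let $\pi$ forget all coordinates except the translates of $g_0$.

Let $\iota(x)$ be the array of translates of $F$ at $(x,0)$, and let $m_x$ be the invariant measure on its $R$-orbit closure. By uniqueness of the ergodic decomposition, $m_x$ and $\pi_*m$ have the same law.

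Choose $x$ according to $\mu$. Then choose $m$ according to $\kappa$ conditioned on $\pi_*m=m_x$. Finally choose $z\in K_m$ according to the continuous disintegration of $m$ at the point $\iota(x)$. This last measure depends measurably on $(x,m)$, being the limit of $m$ conditioned on preimages of shrinking balls. Let $X'$ be the resulting space of pairs $(x,z)$. Each choice is equivariant, the last by uniqueness of the continuous disintegration. So the horizontal group preserves the measure of $X'$.

Put $\hat g((x,z),t)=g(R^tz)$. Every $z\in K_m$ is generic for $m$ and satisfies $\sup_t|g(R^tz)|=\max_{K_m}|g|$. This gives all the assertions but the last. For the last, $z$ lies in the $R$-orbit closure of an $m$-typical point, and the orbit closure of a nilsequence on $H$ consists of nilsequences. ∎

Part (a) of the next lemma is a measurable form of the representation of nilsequences as correlations in [Fr].

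**Lemma 2.3.** (a) *Any nilfamily on $X$ can be approximated in $\|\cdot\|_\circ$, on extensions, by uniformly bounded sums of products $\prod_lh_l(T^{tw_l}x)$, where the $w_l$ act trivially on $X$.*

(b) *For polynomial families $G_j$ and polynomials $r_j\colon\mathbb Z^d\to\mathbb Z$, $\mathbf p_j\colon\mathbb Z^d\to\mathbb Z^\ell$, the sequence $\int\prod_jG_j(T^{\mathbf p_j(n)}x,r_j(n))\,d\mu$ has a mean. This mean may be computed by iterating in any order. In particular, polynomial families have models.*

(c) *Let $G$ be a polynomial family and $\mathcal K$ a list of $r$ horizontal groups. Form $G^\otimes$ on $X^{\mathcal K}$ separately for each $t$. Then*
$$\mathbf M_t\|G(\cdot,t)\|_{\mathcal K}^{2^r}=\|\tilde G\|_{\mathcal K}^{2^r},\qquad \|\widetilde{G^\otimes}\|_{\mathcal H}=\|\tilde G\|_{\mathcal K,\mathcal H}^{2^r}\quad\text{for every list }\mathcal H.$$

**Proof.** (a) By (Z5) and Lemmas 2.1 and 2.2, we may assume that $\tilde F$ is $Z(R^s)$-measurable. Take a separated copy $(R-w_1,\dots,R-w_s)$ of this list. By Lemma 1.3, on an extension $\tilde F$ is measurable with respect to $\bigvee_lI(R-w_l)$. Apply Lemmas 2.1 and 2.2 again.

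(b) By (a), existence reduces to Walsh's convergence theorem for polynomial multiple averages [W], which holds along all Følner sequences [ZK]. An iterated mean is a limit along a suitable Følner sequence of product sets.

(c) By (Z2), the two sides of each identity come from means of the same sequence, taken in different orders. ∎

## 3. Control by horizontal seminorms

In this section
$$\varphi(n)=\int F(x,n)\prod_{j=1}^kF_j(T^{\mathbf p_j(n)}x,n)\,d\mu,\qquad n\in\mathbb Z,\tag{3.1}$$
where $k\ge1$ and $F,F_j$ are nilfamilies.

We recall the PET ordering. Let $\mathcal P$ be a finite set of vector polynomials, taken modulo constants, and let $\mathbf q\in\mathcal P$. For each positive degree, count the distinct leading coefficients of that degree in $\mathcal P-\mathbf q$. Order the resulting vectors lexicographically, highest degree first. The least of them, over $\mathbf q$, is the *type* of $\mathcal P$.

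Suppose $\mathbf q$ attains the type. Delete $\mathbf q$, and replace every other $\mathbf p$ by finitely many polynomials
$$\mathbf p(n+c)-\mathbf q(n+c)+\mathbf q(n).\tag{3.2}$$
The new set is empty or has smaller type. Indeed, the counts relative to $\mathbf q$ are unchanged, and they decrease when the base is moved to an element whose difference from $\mathbf q$ has least degree.

**Lemma 3.1.** *Let $U$ be a horizontal group, and suppose no $\mathbf p_j$ is constant modulo $\mathbb QU$. Let $a_j$ be the leading coefficient of $\mathbf p_j$ modulo $\mathbb QU$, and let $W_j$ be generated by $U$ and an integer vector representing a nonzero multiple of $a_j$. If $F$ is $U$-invariant and $\tilde F\perp Z(W_1^\infty,\dots,W_k^\infty)$, then $\varphi$ is null.*

**Proof.** It suffices to prove that $\mathbf M\varphi=0$ in all such situations. Indeed, $|\varphi|^2$ is bounded by the corresponding sequence on $X^{(W_1)}$, which satisfies the hypotheses by Lemma 2.3(c). Assume all the families are bounded by $1$.

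Let $D$ be the largest degree of the $\mathbf p_j$ modulo $\mathbb QU$, and let $\mathcal P$ consist of those attaining it. We induct on $D$, and then on the type of $\mathcal P$, computed without reduction modulo $\mathbb QU$.

*The case $D=1$.* Passing to arithmetic progressions, we may assume that $a_j\in\mathbb Z^\ell$ and $\mathbf p_j(n)-\mathbf p_j(0)-na_j\in U$. This preserves the hypothesis, by the first identity of Lemma 2.3(c). By Lemma 2.3(a), after adding the new generators to $U$, we may also assume that the $F_j$ do not depend on their second variable.

Apply van der Corput's inequality to eliminate the function at a polynomial $\mathbf q=\mathbf p_j$ attaining the type. The remaining polynomials are replaced by (3.2) with $c\in\{0,m\}$. By $U$-invariance, the two copies of $F$ merge into $F\cdot\gamma_j^m\bar F$, where $\gamma_j=(-a_j,1)$.

At each step the type falls and the number of polynomials at most doubles. So the procedure ends after a number of steps bounded by some $s$ independent of the shifts $m$. Hölder's inequality and (Z1), (Z2) then give
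$$|\mathbf M\varphi|\le\|\tilde F\|_{\gamma_1^s,\dots,\gamma_k^s}.$$
The model of $F$ is measurable with respect to $I(U)$ and to $Z(R^\infty)$. By (Z4), its factor $Z(\gamma_1^s,\dots,\gamma_k^s)$ is contained in $Z(W_1^\infty,\dots,W_k^\infty)$. So the right side is zero.

*The case $D\ge2$.* Let $\mathbf q\in\mathcal P$ attain the type, and let $b$ be its leading coefficient modulo $\mathbb QU$. Changing variables by $T^{-\mathbf q(n)}$ gives $\varphi(n)=\int\Psi(x,n)\Phi(x,n)\,d\mu$. Here the nilfamily $\Psi$ collects the terms with $\mathbf p_j-\mathbf q$ constant. By (Z5), it suffices to show that $\|\tilde\Phi\|_{R^s}=0$ for every $s$.

We have $\|\tilde\Phi\|_{R^s}^{2^s}=\mathbf M_{m\in\mathbb Z^s}\mathbf M\varphi_m$, where $\varphi_m$ has the form (3.1) with the same $F$. Its polynomials are (3.2), with $c=\epsilon\cdot m$ and with $\mathbf p$ either $0$ or a surviving $\mathbf p_j$. The pair $\mathbf p=0$, $\epsilon=0$ gives $F$ itself.

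For $m$ outside finitely many hyperplanes, the leading coefficients modulo $\mathbb QU$ of the other polynomials are nonzero. Denote them by $a'_1(m),\dots,a'_K(m)$. Each has one of the forms
$$a_j,\qquad a_j-D(\epsilon\cdot m)b,\qquad -D(\epsilon\cdot m)b\qquad(\epsilon\ne0).$$
Let $P_m$ be the projection onto the box factor, with infinite multiplicities, of the spans of $U$ and $a'_i(m)$, $i\le K$. Realize $P_m\tilde F$ and $\tilde F-P_m\tilde F$ by Lemma 2.2. The inductive hypothesis applies to the second, so $|\mathbf M\varphi_m|\le\|P_m\tilde F\|_2$.

Let $m_0,\dots,m_K$ be such that, for each $\epsilon\neq0$, the numbers $\epsilon\cdot m_l$ are distinct. Concatenate the $K+1$ factors by (Z4). By pigeonhole, the rational span of each resulting group contains $U$, $a'_i(m_l)$ and $a'_i(m_{l'})$ for some $i$ and $l\ne l'$. It therefore contains some $W_j$. Hence $P_{m_0}\cdots P_{m_K}\tilde F=0$.

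Let $Q$ be the average of the $P_m$ over a growing box. Almost all tuples are as above, so
$$\langle Q\tilde F,\tilde F\rangle^{K+1}\le\langle Q^{K+1}\tilde F,\tilde F\rangle\to0.$$
Thus the averages of $\|P_m\tilde F\|_2^2$ tend to zero. ∎

**Proposition 3.2.** *Let $V_j$ be the group generated by the vectors $\mathbf p_j(n)-\mathbf p_j(0)$, and let $\mathcal V=(V_1,\dots,V_k)$. If $\tilde F\perp Z(\mathcal V^\infty)$, then $\varphi$ is null.*

**Proof.** Call $g\in\mathcal C(Y)$ *void* if (3.1) is null for every realization $F$ of $g$ and all nilfamilies $F_j$. By Lemma 2.2, void functions form a $\|\cdot\|_*$-closed subspace, and voidness may be checked in an extension of $Y$.

For $U\le\mathbb Z^\ell$ we prove that every $U$-invariant $g\in\mathcal C(Y)$ orthogonal to $Z(\mathcal V^\infty)$ is void. We use downward induction on the rank of $U$, allowing any number of adjoined generators. The case $U=0$ is the proposition. We may assume that $\mathcal C(Y)$ generates $Y$.

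If some $V_j\subseteq\mathbb QU$, then $g=0$. Otherwise let $W_j$ be as in Lemma 3.1. By that lemma, the part of $g$ orthogonal to $Z(\mathcal V^\infty,W_1^\infty,\dots,W_k^\infty)$ is void. For the remaining part, add the groups $W_j$ to the list $\mathcal V^\infty$ one at a time. By (Z3) and martingale convergence, it suffices to treat
$$h\in\mathcal C(Y),\qquad h\text{ measurable for }Z(W,\mathcal K),\qquad h\perp Z(\mathcal V^\infty,\mathcal K),$$
where $W$ is one of the $W_j$ and $\mathcal K$ is a finite nonempty horizontal list.

Let $\mathcal S=(S_1,\dots,S_r)$ be a separated copy of $\mathcal K$. By Lemmas 1.3 and 2.1, on an extension $h$ is a $\|\cdot\|_*$-limit of sums of products $\chi\prod b_l$ of $R$-nil functions. Here $\chi$ is $W$-invariant, $b_l$ is $S_l$-invariant, and $|b_l|\le1$. Subtract the projection onto $Z(\mathcal V^\infty,\mathcal S)$. This factor contains the $b_l$, so we may assume that $\chi$ is orthogonal to it.

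If $F=\hat\chi\prod\hat b_l$, then by (Z1), $|\varphi|^{2^r}$ is bounded by the sequence (3.1) formed on $X^{\mathcal S}$ from $\hat\chi^\otimes$ and the $F_j^\otimes$. The nilfamily $\hat\chi^\otimes$ is $W$-invariant. By Lemma 2.3(c), in its model it is orthogonal to $Z(\mathcal V^\infty)$. As $W$ has larger rank than $U$, this sequence is null. ∎

## 4. The decomposition

Call a polynomial family $G$ *negligible* if
$$n\mapsto\int G(x,q(n))H(x,n)\,d\mu\tag{4.1}$$
is null for every nonconstant polynomial $q\colon\mathbb Z^d\to\mathbb Z$ and every *test function* $H$. A test function is a finite product, defined on an extension of $X$, of terms of two kinds:

* $\Omega(x,r(n))$, with $\Omega$ a nilfamily and $r$ a polynomial;
* $h(T^{p(n)w}x)$, with $h$ bounded, $w$ horizontal, and $1,q,p$ linearly independent.

It suffices to check this for $d=1$. For large $D$, restriction to any curve $n=a+(m,m^D,\dots,m^{D^{d-1}})$ preserves the independence conditions. By Lemma 2.3(b), we may average the squared modulus of (4.1) first in $m$ and then in $a$.

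Call $G$ *decomposable* if for every $\varepsilon>0$ there are, on an extension, a nilfamily $\psi$ and a negligible $N$ with $\|G-\psi-N\|_\circ<\varepsilon$. This property is preserved by sums, by $\|\cdot\|_\circ$-limits, and by multiplication by nilfamilies.

**Lemma 4.1.** *If $G$ is decomposable and $\tilde G\perp Z(R^\infty)$, then $G$ is negligible.*

**Proof.** Write $G=\psi+N+E$ with $\|E\|_\circ<\varepsilon$. On every infinite arithmetic progression, both $G$ and $N$ are orthogonal in the mean to $\psi$. For $G$ this follows from (Z5), and for $N$ from the definition with $q(n)=n$.

So $a(t)=\|\psi(\cdot,t)\|_2^2$ has mean at most $\varepsilon^2$ on every progression. It is an integral of nilsequences, and Lemma 1.2 gives $\mathbf M(a\circ q)\le\varepsilon^2$. Thus the averages of the modulus of (4.1) have upper limit at most $2\varepsilon\|H\|_\infty$. ∎

**Theorem 4.2.** *For any nilfamily $F$, bounded functions $f_1,\dots,f_k$, and horizontal vectors $v_0,\dots,v_k$, the family*
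$$F(T^{tv_0}x,t)\prod_{j=1}^kf_j(T^{tv_j}x)$$
*is decomposable.*

**Proof.** We induct on $k\ge0$. Put
$$e_j=(-v_j,1)\quad(0\le j\le k),\qquad u_0=e_0-R,\qquad u_j=e_0-e_j\quad(1\le j\le k).$$
The $u_j$ are horizontal. Adding a new trivially acting generator to each $v_j$, we may assume that $R,e_0,\dots,e_k$ are part of a basis of $\Gamma$. Our family is $F_0F_1\cdots F_k$, where $F_0$ is $e_0$-nil and $F_j$ is $e_j$-invariant for $j\ge1$.

By the change of variables $(x,t)\mapsto(T^{tv_0}x,t)$, Lemmas 2.1 and 2.2 hold with $e_0$ in place of $R$. *In this proof, $\mathcal C(Y)$, $\|\cdot\|_*$ and realizations refer to $e_0$, and every $Y$ is generated by $\mathcal C(Y)$.*

Call $g\in\mathcal C(Y)$ *good* if $F_0F_1\cdots F_k$ is decomposable for every realization $F_0$ of $g$ and all $e_j$-invariant $F_j$. Good functions form a $\|\cdot\|_*$-closed subspace, and goodness may be checked in an extension. We must show that every $g$ is good. Put
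$$Y_j=Z(e_1,\dots,e_k,u_0^\infty,\dots,u_j^\infty),\qquad 0\le j\le k.$$

*Step 1: every $g\perp Y_k$ is good.* Let $F(T^{tv_0}x,t)$ realize $g$, and let $\mathcal K=(u_0^s,\dots,u_k^s)$ have length $r$. The sequence $\|F(\cdot,t)\|_{\mathcal K}^{2^r}$ is a nonnegative integral of nilsequences, and has mean zero by Lemma 2.3(c). By Lemma 1.2, it is null along every nonconstant $q$. So, in its model, the nilfamily $F(x,q(n))$ is orthogonal to $Z(u_0^\infty,\dots,u_k^\infty)$.

Consider (4.1) for our product, with $d=1$. Relative to $q(n)v_0$, the other functions sit at $-qv_0$, at $q(v_j-v_0)$, and at $pw-qv_0$. The rational spans of the nonconstant coefficients of these polynomials contain $u_0$, $u_j$ and $u_0$ respectively. By Proposition 3.2, the product is negligible.

*Step 2: every $Y_0$-measurable $g$ is good.* By Lemma 2.1, we may replace $u_0^\infty$ by $u_0^s$. By Lemma 1.3, on an extension $g$ is measurable with respect to $Z(u_0^s)\vee\bigvee_{i\geq1}I(e_i)$. Since the whole system is $Z(e_0^\infty)$, (Z4) gives $Z(u_0^s)\subseteq Z(\langle e_0,R\rangle^\infty)$.

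So $g$ is a $\|\cdot\|_*$-limit of sums of products $\chi b_1\cdots b_k$ of $e_0$-nil functions, with $\chi$ being $\langle e_0,R\rangle$-nil and $b_i$ being $e_i$-invariant. By Lemma 2.2, $\hat\chi$ is $R$-nil. The family $\prod_{i=1}^k\hat b_iF_i$ is decomposable by induction, or equals $1$ if $k=0$.

*Step 3: for $1\le j\le k$, if all $Y_{j-1}$-measurable $g$ are good, so are all $Y_j$-measurable $g$.* Again we may take all multiplicities equal to a finite $s$. Let $\mathcal S=(S_1,\dots,S_r)$ be a separated copy of $(u_0^s,\dots,u_{j-1}^s)$, and put
$$B=Z(R^\infty,e_1,\dots,e_k,\mathcal S).$$

We first show that $B\subseteq Y_{j-1}$ on $Y$. In an extension given by Lemma 1.3,
$$B\subseteq Z(R^\infty)\vee\bigvee_{i\geq1}I(e_i)\vee\bigvee_lI(S_l).$$
There $Z(R^\infty)\subseteq Z(u_0^\infty)$ by (Z4), so $B\subseteq Z(u_0^\infty,e_1,\dots,e_k,\mathcal S)$. By (Z3) this inclusion descends to $Y$, where $\mathcal S$ acts as $(u_0^s,\dots,u_{j-1}^s)$. Hence $E(g|B)$ is good, and we may assume that $g\perp B$.

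Next apply Lemma 1.3 with $\mathcal E=(u_j^s,e_j)$. Each entry of $\mathcal E$, together with $e_0$, generates $\langle e_0,e_j\rangle$. So, by (Z4), on an extension $g$ is measurable with respect to $J\vee\bigvee_lI(S_l)$, where
$$J=Z(\langle e_0,e_j\rangle^\infty)\vee\bigvee_{i\ge1,\ i\ne j}I(e_i).$$
Thus $g$ is a $\|\cdot\|_*$-limit of sums of products $\chi\prod b_l$ of $e_0$-nil functions, where $\chi$ is $J$-measurable, $b_l$ is $S_l$-invariant, and $|b_l|\le1$. Subtract the projection onto $B$. The $b_l$ are $B$-measurable, so by (Z3) we may assume in addition that $\chi\perp B$.

We show that $\hat\chi\prod\hat b_l\cdot F_1\cdots F_k$ is negligible. Put $G=\hat\chi F_1\cdots F_k$, and work on an extension carrying the test function $H$. By (Z1),
$$\Bigl|\int\Bigl(G\prod_l\hat b_l\Bigr)(x,q(n))H(x,n)\,d\mu\Bigr|^{2^r}\le\int_{X^{\mathcal S}}G^\otimes(\cdot,q(n))\,H^\otimes(\cdot,n).$$
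Since $H^\otimes$ is a test function, it suffices to verify the two hypotheses of Lemma 4.1 for $G^\otimes$.

First, $\chi$ is $J$-measurable. By Lemmas 2.1 and 2.2, we may therefore assume that $\hat\chi$ is a bounded $\|\cdot\|_\circ$-limit of sums of products of one $e_j$-nil family and $k-1$ families invariant under the respective $e_i$, $i\ne j$. The same then holds for $G$ and for $G^\otimes$. By induction on $k$, with $v_j$ in the role of $v_0$, the family $G^\otimes$ is decomposable.

Second, in the joint model of $\hat\chi,F_1,\dots,F_k$, the first function is orthogonal to $B$ and the others are $B$-measurable. So $\tilde G\perp B$, and $\|\tilde G\|_{\mathcal S,R^m}=0$ for all $m$. By Lemma 2.3(c), $\widetilde{G^\otimes}\perp Z(R^\infty)$.

This completes Step 3. The three steps show that both $E(g|Y_k)$ and $g-E(g|Y_k)$ are good, for every $g$. ∎

**Corollary 4.3.** *If $f_0\perp Z(v_0^\infty,v_0-v_1,\dots,v_0-v_k)$, then $G(x,t)=\prod_{j=0}^kf_j(T^{tv_j}x)$ is negligible.*

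**Proof.** In the joint model, the term $j=0$ is orthogonal to $Z(R^\infty,e_1,\dots,e_k)$, and the other terms are measurable with respect to this factor. So $\tilde G\perp Z(R^\infty)$. Apply Theorem 4.2 and Lemma 4.1. ∎

**Proof of Theorem 0.1.** Absorb the constant terms of the $p_i$ into the $f_i$, and group proportional polynomials. Then
$$\varphi(n)=\int f_0(x)\prod_{c=1}^mG_c(x,q_c(n))\,d\mu .$$
Each $G_c$ has the form $\prod_jf_j(T^{tv_j}x)$, each $q_c$ is nonconstant, and $1,q_c,q_{c'}$ are linearly independent for $c\ne c'$.

Using Theorem 4.2, replace $G_1,\dots,G_m$ in turn by nilfamilies $\psi_1,\dots,\psi_m$ on successive extensions. At stage $c$, the product of the other terms is a test function for $q_c$. This remains true after any dominant substitution for $n$, because such a substitution preserves linear independence. So each replacement changes the sequence by a strongly null sequence plus an arbitrarily small uniform error.

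The final sequence $\int f_0(x)\prod_c\psi_c(x,q_c(n))\,d\mu$ is an integral of nilsequences. By Theorem 1.1, it is a nilsequence plus a null-sequence. The null part is itself an integral of nilsequences, so it is strongly null by Lemma 1.2.

Thus $\varphi$ is a uniform limit of sums $\alpha_i+\lambda_i$, with $\alpha_i$ nilsequences and $\lambda_i$ strongly null. Since $\|\alpha_i-\alpha_j\|_\infty\le\|(\alpha_i+\lambda_i)-(\alpha_j+\lambda_j)\|_\infty$, both summands converge uniformly. ∎

## 5. Jointly intersective polynomials

Let $p=(p_1,\dots,p_k)$ be jointly intersective, and write $Z_i=Z(T_i^\infty)$. We first prove recurrence for sets $A_i\in Z_i$. For the factors $Z(T_i^s)$ with finite $s$, this is the core of [FS]. We need $s=\infty$, so we give a proof. Lemmas 5.1 and 5.2 are versions of the two main ingredients of [FS].

**Lemma 5.1.** (a) *For every nilsequence $\omega$ on $\mathbb Z^d$ there is $M$ such that, for all $n,h$, some $j\in\{1,\dots,M\}$ satisfies $|\omega(n+jh)-\omega(n)|\le\frac12$.*

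(b) *Let $(\omega_x)$ be a measurable family of $[0,1]$-valued nilsequences on a finite measure space $(B,\nu)$, satisfying (a) with a common $M$. Let $\alpha$ be the nil component of $\int\omega_x\,d\nu$. If $\mathfrak u$ is an ultrafilter with $\lim_{\mathfrak u}\omega_x=1$ for all $x$, then $\lim_{\mathfrak u}\alpha\ge\nu(B)/(2M)$.*

**Proof.** (a) It suffices to treat a basic nilsequence, with $\frac14$ in place of $\frac12$. The sequences $j\mapsto\omega(n+jh)$ come from polynomial orbits, adapted to the lower central series, on one nilmanifold. Such orbits form a compact set, the Hall–Petresco nilmanifold (see [HK2]). If no $M$ worked, a limit would be a nilsequence $b$ with $|b(j)-b(0)|\ge\frac14$ for all $j\ge1$. This contradicts recurrence.

(b) Put $(\mathfrak u\omega)(h)=\lim_{n\to\mathfrak u}\omega(n+h)$. As hulls are distal and uniquely ergodic, this is a mean preserving automorphism of the algebra of nilsequences. So, for a nilsequence $\theta$ and $j\ge1$, the functional $\omega\mapsto\mathbf M_h\,\theta(h)(\mathfrak u\omega)(jh)$ has the form $\mathbf M(\theta'\omega)$ for a fixed nilsequence $\theta'$. Such a functional commutes with integration in $x$ and vanishes on null-sequences.

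By (a), $\sum_{j=1}^M(\mathfrak u\omega_x)(jh)\ge\frac12$ for all $h$. Hence the nilsequence $\sum_{j=1}^M(\mathfrak u\alpha)(jh)-\frac12\nu(B)$ has nonnegative mean against every $\theta\ge0$. It is therefore nonnegative. Put $h=0$. ∎

**Lemma 5.2.** *If $Y'\to Y$ is a compact extension for a transformation $T$, and $g$ is a $T$-nil function on $Y'$, then $t\mapsto E(|T^tg-g|^2\,|\,Y)(y)$ is a nilsequence for almost every $y$.*

**Proof.** Let $(\mu_y)$ be the disintegration over $Y$. By Lemma 2.1(a), only the cross term $\int T^tg\cdot\bar g\,d\mu_y$ needs attention. Let $L_y$ be the closed subspace of those $h\in L^2(\mu_y)$ for which $\int T^tg\cdot h\,d\mu_y$ is a nilsequence.

Let $K$ be a bounded invariant function on $Y'\times_YY'$. By Lemma 2.1(a), the function $z'\mapsto\int g(z)K(z,z')\,d\mu_y(z)$, where $y$ is the image of $z'$, is $T$-nil. By invariance of $K$, this says that $K(\cdot,z')\in L_y$ for almost every $z'$. Hence $\int K(\cdot,z')f(z')\,d\mu_y(z')\in L_y$ for bounded $f$.

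For a compact extension, such functions span a dense subspace of $L^2(Y')$ [Fu, Chapter 6]. So $\bar g\in L_y$ for almost every $y$. ∎

Fix a Følner sequence in $\mathbb Z^d$, and measure densities along it. A *window* is a nilsequence $\Omega\colon\mathbb Z^k\to[0,1]$ with $\Omega(0)=1$. Call $E\subseteq\mathbb Z^d$ *large* if $E\cap\{\Omega\circ p>0\}$ has positive upper density for every window $\Omega$.

By [BLL], for jointly intersective $p_i$, the closure of an orbit $a_1^{p_1(n)}\cdots a_k^{p_k(n)}x$ on a nilmanifold contains $x$. Therefore $\mathbb Z^d$ is large.

**Proposition 5.3.** *If $A_i\in Z_i$, then for almost every $x\in\bigcap_iA_i$ the set $E_x=\{n:T_i^{p_i(n)}x\in A_i\text{ for all }i\}$ is large.*

**Proof.** Call a factor $Y$ *recurrent* if the assertion holds whenever $A_i\in Y\cap Z_i$. The trivial factor is recurrent. We first prove the assertion for sets $A_i\in Z_i$ with the following property.

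$(*)$ For every $\varepsilon>0$ there are a recurrent factor $Y$ and $T_i$-nil functions $g_i$ such that $\|1_{A_i}-g_i\|_2<\varepsilon$ and $E(|T_i^tg_i-g_i|^2|Y)$ is almost everywhere a nilsequence in $t$.

Suppose the assertion fails. The windows form a Borel set: nilsequences are the uniform closure of those given by Lipschitz functions, and the latter form a $\sigma$-compact set in the product topology. By measurable selection, there are $B\subseteq\bigcap A_i$ of measure $\beta>0$ and a measurable family of windows $\Omega_x$, $x\in B$, such that $\omega_x=\Omega_x\circ p$ vanishes on $E_x$ outside a set of density zero. Shrinking $B$, assume that the $\omega_x$ satisfy Lemma 5.1(a) with one $M$.

Apply $(*)$ with $\varepsilon<\beta/(16kM)$. The set
$$G_i=\bigl\{E(|1_{A_i}-g_i|^2|Y)\le\varepsilon\bigr\}$$
belongs to $Y\cap Z_i$ by (Z3), and has measure at least $1-\varepsilon$. The set where $\mu_y(B)\ge\beta/2$ has measure at least $\beta/2$. So we may fix a typical $y\in\bigcap G_i$ with $\mu_y(B)\ge\beta/2$.

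The set $E'=\{n:T_i^{p_i(n)}y\in G_i\text{ for all }i\}$ is large, and products of windows are windows. Hence some ultrafilter $\mathfrak u$ contains $E'$, all the sets $\{\Omega\circ p>0\}$, and all sets of density one. Along $\mathfrak u$ we have $\Theta(p(n))\to\Theta(0)$ for every nilsequence $\Theta$. By $(*)$ and the triangle inequality,
$$\lim_{\mathfrak u}\|T_i^{p_i(n)}1_{A_i}-1_{A_i}\|_{L^2(\mu_y)}\le2\sqrt\varepsilon .$$
So $\lim_{\mathfrak u}\mu_y\{x\in B:n\notin E_x\}\le4k\varepsilon$.

By dominated convergence, the averages of $\int_B\omega_x1_{E_x}\,d\mu_y$ tend to zero, so this sequence tends to zero along $\mathfrak u$. Therefore $\lim_{\mathfrak u}\int_B\omega_x\,d\mu_y\le4k\varepsilon$. But Lemma 5.1(b) bounds this limit below by $\beta/(4M)$, a contradiction.

Now let $Y'$ be the join of a chain of recurrent factors, and let $A_i\in Y'\cap Z_i$. By (Z5) and Lemma 2.1(a), we can choose the $g_i$ measurable with respect to one member of the chain. Then $(*)$ holds, so $Y'$ is recurrent. Hence there is a maximal recurrent factor $Y$.

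If $Y\ne X$, the Furstenberg–Katznelson structure theorem [Fu, Chapter 6] gives a strictly larger factor $Y'$ such that $Y'\to Y$ is compact or weakly mixing for each $T_i$. Given $A_i\in Y'\cap Z_i$, choose $T_i$-nil approximants $g_i$ on $Y'$. In the compact case, Lemma 5.2 applies. In the weakly mixing case, $Y'\cap Z_i\subseteq Y$, so $g_i$ is $Y$-measurable. Thus $(*)$ holds and $Y'$ is recurrent, contrary to maximality. ∎

**Proof of Theorem 0.2.** No linear combination of the $p_i$ is a nonzero constant. Discard the zero polynomials. In each class of proportional ones, replace the $p_i$ by a generator of their $\mathbb Z$-span, and the $T_i$ by the corresponding powers. The polynomials remain jointly intersective. They are now equal within each *class* of indices, and $1,p_i,p_j$ are linearly independent when $i,j$ lie in different classes.

For a nonempty subset $e$ of a class $c$, let $I_e$ be the factor invariant under all $T_iT_j^{-1}$, $i,j\in e$. For $i\in e$ put
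$$W_e=(I_e\cap Z_i)\vee\bigvee_{l\in c\setminus e}I_{e\cup\{l\}} .$$
This does not depend on $i$. By Lemma 1.3, after passing to an extension, we may assume for all such $e$ and $i$ that
$$I_e\cap Z\bigl(T_i^\infty,(T_iT_l^{-1})_{l\in c\setminus e}\bigr)\subseteq W_e.\tag{5.1}$$

Define a coupling $\rho$ of $k+1$ copies of $\mu$ by $\int f_0\otimes\dots\otimes f_k\,d\rho=\mathbf M\varphi$, with $\varphi$ as in Theorem 0.1. If $g$ is $I_e$-measurable and $i,j\in e$, then $g(x_i)=g(x_j)$ $\rho$-almost everywhere. So $I_e$ defines a single $\sigma$-algebra on $(X^{k+1},\rho)$. Put
$$X_j^m=Z_j\vee\bigvee_{e\ni j,\ |e|\ge m}I_e .$$
We prove the following by downward induction on $m$.

$(\mathrm C_m)$ If $A_0$ is measurable, $A_j\in X_j^m$ for $j\ge1$, and $\rho(A_0\times\dots\times A_k)=0$, then $\mu(\bigcap_{j=0}^kA_j)=0$.

Since $X_j^1=X$, the case $m=1$ gives the theorem.

For $m>k$ we have $X_j^m=Z_j$. If $\rho(A_0\times\dots\times A_k)=0$, then along a suitable Følner subsequence $E_x$ has density zero for almost every $x\in A_0$. So Proposition 5.3 gives $(\mathrm C_m)$.

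Assume $(\mathrm C_{m+1})$. Below, $e$ ranges over the $m$-element subsets of classes. Let $\mathcal Y$ be generated by $x_0$ and by the $\sigma$-algebras $X_j^{m+1}$ in the coordinates $x_j$. We claim that, for bounded $I_e$-measurable $g$,
$$E_\rho\Bigl(g\,\Big|\,\mathcal Y\vee\bigvee_{e'\ne e}I_{e'}\Bigr)=E_\mu(g|W_e).\tag{5.2}$$

The right side is $\mathcal Y$-measurable, so we may assume that $g\perp W_e$. By (5.1) and (Z3), $g$ is then orthogonal to the box factor in (5.1). Test $g(x_i)$ against a product of generators of the $\sigma$-algebra in (5.2). Approximate the $Z_j$-measurable terms by $T_j$-nil ones. These terms, the function of $x_0$, and all terms from other classes form a test function. Each remaining term is $I_{e'}$-measurable for some $e'\subseteq c$ with $e'\not\subseteq e$, and can be placed at a coordinate $l\in c\setminus e$. By Corollary 4.3 the integral vanishes. This proves (5.2). In particular, the $I_e$ are conditionally independent over $\mathcal Y$.

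Let $A_j$ be as in $(\mathrm C_m)$. Choose finite partitions $\mathcal P_e\subseteq I_e$, and put
$$\mathcal V=\mathcal Y\vee\bigvee_e\mathcal P_e,\qquad \mathcal V_j=X_j^{m+1}\vee\bigvee_{e\ni j}\mathcal P_e,\qquad A_j'=\Bigl\{E(1_{A_j}|\mathcal V_j)>\tfrac k{k+1}\Bigr\}.$$
For $I_e$-measurable $g$, the function $E_\rho(g|\mathcal V)$ equals $E(g1_P|W_e)/E(1_P|W_e)$ on each atom $P\in\mathcal P_e$. It is thus $\mathcal V_j$-measurable for $j\in e$. By conditional independence, and approximation by sums of products,
$$E_\rho(1_{A_j}(x_j)|\mathcal V)=E(1_{A_j}|\mathcal V_j)(x_j).$$
So, on the $\mathcal V$-measurable set $A_0\times A_1'\times\dots\times A_k'$, the null event $A_0\times\dots\times A_k$ has conditional probability at least $1/(k+1)$. Hence this set is $\rho$-null.

Fix atoms $P_e\in\mathcal P_e$. On $\bigcap_{e\ni j}P_e$, the set $A_j'$ agrees with some $B_j\in X_j^{m+1}$. Therefore $(A_0\times B_1\times\dots\times B_k)\cap\bigcap_eP_e$ is $\rho$-null. By (5.2), it stays null when each $P_e$ is replaced by the larger set $\{E(1_{P_e}|W_e)>0\}$. Now $(\mathrm C_{m+1})$ applies, and gives
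$$\mu\Bigl(A_0\cap\bigcap_jB_j\cap\bigcap_eP_e\Bigr)=0.$$
Summing over the atoms, we get $\mu(A_0\cap\bigcap_jA_j')=0$. As the partitions increase to generate the $I_e$, we have $\mu(A_j\setminus A_j')\to0$. This proves $(\mathrm C_m)$. ∎
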